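\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\rad}{\operatorname{rad}}

\title{\bf Critical exponent inequalities for percolation\\ on both sides of the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an exponential moment inequality for the finite clusters of Bernoulli bond percolation, by comparing a cluster with the critical clusters around it. With this method we strengthen Hutchcroft's inequalities $\gamma\le\delta-1$ and $\Delta\le\delta$, and obtain counterparts above $p_c$. The following hold on every unimodular transitive graph.
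\begin{enumerate}
\item In both inequalities, $\delta$ may be replaced by an exponent $\delta_*\le\delta$ that depends only on the critical two-point function. On $\Z^d$ this gives $\gamma\le\max\{1,\,2(2-\eta)/(d-2+\eta)\}$.
\item The exponents of finite supercritical clusters satisfy $\Delta'\le\Delta_*$ and $\gamma'\le\Delta_*-\beta$, where $\Delta_*=\delta+2\delta(1-\beta)/(\delta-1)<\delta+2$. Both inequalities are saturated in mean-field.
\item The triangle condition implies that $\gamma'=1$ and $\Delta'=2$. On $\Z^d$ with $d\ge11$, the probability at $p_c+\eps$ that the cluster of the origin is finite and has at least $n$ vertices is of order $n^{-1/2}\exp[-\Theta(\eps^2n)]$ for all $n\le\eps^{1-d/2}$.
\end{enumerate}
\end{abstract}

\section{Introduction}

Much of the rigorous theory of near-critical percolation consists of \emph{transfer principles}, which turn an estimate at the critical point into estimates nearby. Throughout the paper, $G=(V,E)$ is an infinite, connected, simple, unimodular transitive graph of finite degree $D$, for example $\Z^d$. We write $\bP_p$ for the law of Bernoulli bond percolation, $K_x$ for the cluster of $x$, and $K$ for the cluster of a fixed vertex $o$. We set
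\[
\tau_p(x,y)=\bP_p(x\leftrightarrow y),\quad \chi(p)=\bE_p|K|,\quad \theta(p)=\bP_p(|K|=\infty),\quad M(p,h)=\bE_p[1-e^{-h|K|}].
\]

Below $p_c$, transfer principles grow out of proofs of the sharpness of the phase transition \cite{Men,AB,DRT}. Hutchcroft \cite{H20} used the OSSS inequality to obtain a family of differential inequalities, of which a limiting case is
\begin{equation}\label{eq:H}
\frac{d}{dp}\log\bP_p(|K|\ge n)\ge\frac1{2p(1-p)}\left[\frac n{\chi(p)}-1\right].
\end{equation}
His main theorem starts from a critical bound
\begin{equation}\label{eq:vol}
\bP_{p_c}(|K|\ge n)\le Cn^{-1/\delta}\qquad(n\ge1)
\end{equation}
with $\delta>1$, and concludes that for $p<p_c$ and $n,k\ge1$,
\begin{equation}\label{eq:Hthm}
\bP_p(|K|\ge n)\le C'n^{-1/\delta}e^{-c(p_c-p)^\delta n}
\quad\text{and}\quad
\bE_p|K|^k\le k!\left[\frac{C'}{p_c-p}\right]^{k\delta-1}.
\end{equation}
Vanneuville \cite{V} later found an approach through stochastic domination.

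Above $p_c$ the relevant event is $\{n\le|K|<\infty\}$, which is not monotone, and far less is known. Its probability decays rapidly for each fixed $p>p_c$. On $\Z^d$ this rests on the theorem of Grimmett and Marstrand \cite{GM}, and on general transitive graphs it is due to Diskin, Easo, Radhakrishnan, Sudakov, and Tassion \cite{DERST}. These arguments do not give polynomial dependence on $p-p_c$. For instance, the bound on the correlation length in \cite{DKT} is $\exp[C(p-p_c)^{-2}]$. Sharp estimates are available in the plane \cite{Kes}, and on nonamenable graphs for which $\tau_{p_c}$ is bounded on $\ell^2(V)$ \cite{H22b}. They have been missing on $\Z^d$ even for large $d$; see \cite{H22b} and \cite[Section 2]{GHL}.

\medskip

\textbf{The new inequality.} For a finite set $S\subset V$, define the potential
\[
U_S(y)=\sum_{x\in S}\tau_{p_c}(x,y).
\]
We call $S$ \textbf{$A$-sparse} if it is finite and
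\[
\sum_{y\in S}U_S(y)\one(U_S(y)>A)\le\frac{|S|}{2D+4}.
\]

\begin{prop}\label{prop:main}
Let $p_c<p<1$, $0<h\le1$ and $A>0$ satisfy $(p-p_c)M(p_c,h)\ge6Ah$. Then
\[
\bE_p\bigl[2\sinh(h|K|)\,;\,K\text{ is $A$-sparse}\bigr]\le M(p,h)-M(p_c,h).
\]
\end{prop}

The proof has two steps. A last-exit decomposition, as in \cite{H22a}, shows that a sparse set has many expected contacts with critical clusters that meet a ghost field. A sprinkling argument, as in \cite{H23} and \cite[Section 2]{DERST}, shows that each contact costs a factor $e^{-(p-p_c)}$. In \cite{H23,DERST} the contacts are made with an infinite cluster, which is hard to control near $p_c$. We use \emph{critical} clusters in its place and pay a factor $e^{h|K|}$ for doing so. What remains is to show that clusters are rarely dense, and this can be done with the BK inequality.

\subsection{Critical exponent inequalities}

With $\approx$ denoting logarithmic equivalence, the exponents we consider are defined, when they exist, by
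\begin{gather*}
\bP_{p_c}(|K|\ge n)\approx n^{-1/\delta},\qquad \theta(p_c+\eps)\approx\eps^\beta,\\
\bE_{p_c-\eps}|K|^k\approx\eps^{-\gamma-(k-1)\Delta},\qquad
\bE_{p_c+\eps}\bigl[|K|^k;|K|<\infty\bigr]\approx\eps^{-\gamma'-(k-1)\Delta'},
\end{gather*}
and, on $\Z^d$, by $\tau_{p_c}(0,x)\approx|x|^{-(d-2+\eta)}$. One always has $\delta\ge2$ and $\beta\le1$; see \cite[Chapters 9 and 10]{Gri}.

Our first theorem replaces \eqref{eq:vol} by the two-point condition
\begin{equation}\tag{T$_\kappa$}
\#\{x:\tau_{p_c}(o,x)>t\}\le Ct^{-(\kappa+1)/2}\qquad(0<t\le1).
\end{equation}
This is a weaker assumption, since \eqref{eq:vol} implies (T$_\delta$) by Lemma~\ref{lem:hyper}. The theorem therefore contains \eqref{eq:Hthm} for every $\delta>2$.

\begin{thm}\label{thm:sub}
Suppose that {\rm(T$_\kappa$)} holds for some $\kappa>2$. There are positive constants $c$ and $C'$ such that the following hold for all $p<p_c$ and $n,k\ge1$.
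\begin{enumerate}
\item $\bP_p(|K|\ge n)\le e\,\bP_{p_c}(|K|\ge n)\exp[-c(p_c-p)^\kappa n]$.
\item $\bE_p|K|^k\le k!\,[C'/(p_c-p)]^{k\kappa-1}$.
\end{enumerate}
\end{thm}

Let $\delta_*$ be the infimum of those $\kappa>2$ for which (T$_\kappa$) holds. Then
\[
\gamma\le\delta_*-1\le\delta-1\qquad\text{and}\qquad\Delta\le\delta_*\le\delta .
\]
On $\Z^d$ we have $\delta_*=\max\{2,(d+2-\eta)/(d-2+\eta)\}$. The equality $\delta_*=\delta$ is predicted by hyperscaling but is unproven in general, so the gain lies in needing only two-point information. The closest earlier result is in \cite{H22a}, where $\chi$ is bounded when the triangle diagram diverges slowly. Theorem~\ref{thm:sub} allows any value of $\kappa$.

Our second theorem crosses the critical point. Set
\[
\Delta_*=\delta+\frac{2\delta}{\delta-1}(1-\beta).
\]

\begin{thm}\label{thm:super}
Suppose that $\bP_{p_c}(|K|\ge n)=n^{-1/\delta+o(1)}$ and $\theta(p_c+\eps)\le\eps^{\beta+o(1)}$ for some $2\le\delta<\infty$ and $0<\beta\le1$. Then the following hold.
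\begin{enumerate}
\item For every $\Delta_1>\Delta_*$ there is $\alpha>0$ such that $\bP_{p_c+\eps}(n\le|K|<\infty)\le\exp(-n^\alpha)$ for all small $\eps>0$ and all $n\ge\eps^{-\Delta_1}$.
\item For every $k\ge1$, we have $\bE_{p_c+\eps}[|K|^k;|K|<\infty]\le\eps^{\beta-k\Delta_*+o(1)}$ as $\eps\downarrow0$.
\end{enumerate}
\end{thm}

Thus $\Delta'\le\Delta_*$ and $\gamma'\le\Delta_*-\beta$. We know of no earlier upper bounds on these exponents that hold in every dimension. The inequality $\gamma'\ge\beta(\delta-1)$ of Durrett and Nguyen \cite{DN} goes the other way, and the two together give $\gamma'=\delta-1$ whenever $\beta=1$. By Newman's inequality \cite{New} (see also \cite[Section 1.2]{H22a}), the second hypothesis follows from the first with $\beta=2/\delta$. Hence $\Delta'\le\delta+2(\delta-2)/(\delta-1)$.

The ideal statement would be that \eqref{eq:vol} alone implies $\gamma'\le\delta-1$ and $\Delta'\le\delta$. We have not proved this. For $\beta<1$ our bounds exceed these values by less than $3$ and $2$ respectively, and we also use a lower bound on the critical tail. Since we rely on the BK inequality, we do not treat the random cluster model.

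\subsection{The triangle condition and high dimensions}

In the mean-field regime we obtain the moments up to constants. Viewing $\tau_p$ as a matrix, the \textbf{triangle condition} \cite{AN} says that $\nabla:=\tau_{p_c}^3(o,o)<\infty$.

\begin{thm}\label{thm:triangle}
Suppose that $\nabla<\infty$. There are positive constants $c$ and $C$ such that
\[
cn^{-1/2}\exp[-C\eps^2n]\le\bP_{p_c+\eps}(n\le|K|<\infty)\le Cn^{-1/2}\exp[-c(\eps^2n)^{1/3}]
\]
for all small $\eps>0$ and all $n\ge1$. Consequently $\bE_{p_c+\eps}[|K|^k;|K|<\infty]$ is of order $\eps^{1-2k}$ for each $k\ge1$, so that $\gamma'=1$ and $\Delta'=2$.
\end{thm}

The new part is the upper bound. Nonunimodular transitive graphs are covered by \cite{H22b}, so the theorem holds on every locally finite transitive graph with $\nabla<\infty$. On $\Z^d$ we can match the lower bound far beyond the scaling window. The hypothesis of the next theorem holds for $d\ge11$ \cite{HS,Hara,FH}.

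\begin{thm}\label{thm:Zd}
Let $G=\Z^d$ with $d>6$, and suppose that $\tau_{p_c}(0,x)=O(|x|^{2-d})$. There are positive constants $c$ and $C$ such that
\[
\bP_{p_c+\eps}(n\le|K|<\infty)\le Cn^{-1/2}\exp[-c\eps^2n]
\]
for all small $\eps>0$ and all $1\le n\le\eps^{1-d/2}$.
\end{thm}

Some restriction on $n$ is necessary, because for fixed $\eps$ the probability is at least $\exp[-O(n^{(d-1)/d})]$ \cite[Section 8.6]{Gri}. The threshold $\eps^{1-d/2}$ is the order of the expected volume of the infinite cluster in a box of side $\eps^{-1/2}$. We expect, but do not prove, that surface-order decay takes over there.

\section{Background}

\subsection{Notation and standard tools}

We write $\preceq$, $\succeq$ and $\asymp$ for relations holding up to positive constants that do not depend on $p$, $n$ or the scale under consideration. The constants $c$ and $C$ may change from line to line. Percolation on a subgraph $H$ is denoted by $\bP_p^H$, and $G\setminus S$ is the subgraph induced by $V\setminus S$. A \textbf{weight} is a finitely supported function $w:V\to[0,\infty)$, and $w(S)=\sum_{x\in S}w(x)$.

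In a \textbf{ghost field} of intensity $h$, each vertex is independently \textbf{green} with probability $1-e^{-h}$. Thus $M(p,h)$ is the probability that a given vertex is connected to a green vertex.

We use unimodularity only through the mass-transport identity
\begin{equation}\label{eq:MTP}
\bE_p\sum_{y\in K}F(K,y)=\bE_p\bigl[|K|F(K,o)\bigr],
\end{equation}
valid for automorphism-invariant $F\ge0$ vanishing on infinite sets. Finally, we put $\Lambda_j=\{x:\tau_{p_c}(o,x)>2^{-j}\}$ and $U=U_K(o)$, so that for every $J\ge1$,
\begin{equation}\label{eq:levels}
U\le2^{-J}|K|+\sum_{j=1}^J2^{1-j}|K\cap\Lambda_j|.
\end{equation}

\subsection{Consequences of the BK inequality}

The next two lemmas are variants of the tree-graph inequalities of \cite{AN} and of the universal tightness theorem of \cite{H21}.

\begin{lemma}\label{lem:pair}
Let $w$ be a weight, let $\sigma^2=\sum_{x,y}w(x)\tau_p(x,y)w(y)$, and let $H$ be a subgraph containing $o$. For every $l\ge1$,
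\[
\bE_p\sum_{\text{\rm clusters }\cK}w(\cK)^{2l}\le(2l-1)!!\,\sigma^{2l}
\quad\text{and}\quad
\bE_p^H\bigl[w(K)^{2l+1}\bigr]\le(2l+1)!!\,\sigma^{2l}\,\bE_p^H[w(K)].
\]
\end{lemma}

\begin{proof}
Any even number of vertices of a tree, repetitions allowed, can be paired by edge-disjoint paths: take a pairing of least total length. Expand the powers, apply this fact to $x_1,\dots,x_{2l}$ or to $o,x_1,\dots,x_{2l+1}$, and use the BK inequality for each pairing.
\end{proof}

\begin{lemma}\label{lem:pieces}
Let $m\ge1$ be an integer, $\cL_m=\{x:|K_x|>m\}$ and $\pi_m=\bP_p(|K|>m)$. If $w$ is a weight with $w\le1/m$, then
\[
\bE_pe^{w(\cL_m)/4}\le e^{\pi_mw(V)/2}
\quad\text{and}\quad
\bE_p\bigl[e^{w(K)/4};|K|>m\bigr]\le e\,\pi_m\,e^{\pi_mw(V)/2}.
\]
\end{lemma}

\begin{proof}
A finite tree with at least two edges splits, at a centroid, into two edge-disjoint subtrees that each have at least a third of the edges. By repeated splitting, a tree with at least $m$ edges is a union of edge-disjoint subtrees with between $m$ and $3m$ edges each.

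Cover $\cL_m\cap\operatorname{supp}w$ by finitely many disjoint finite open trees with at least $m$ edges, and cut them into such pieces $T_i$. Assign each covered vertex to one piece containing it, and let $V_i$ be the set assigned to $T_i$. Then $w(V_i)\le4$, and $T_i$ is a witness for $\{|K_x|>m\}$ for each of its vertices $x$. Since $e^u\le1+2u$ on $[0,1]$,
\[
e^{w(\cL_m)/4}\le\prod_i\Bigl(1+\frac{w(V_i)}2\Bigr)\le\sum_X\prod_{x\in X}\frac{w(x)}2,
\]
where the sum is over those $X\subseteq\operatorname{supp}w$ for which the events $\{|K_x|>m\}$, $x\in X$, occur disjointly. By the BK inequality the expectation is at most $\prod_x(1+\pi_mw(x)/2)$, which proves the first claim.

For the second, cover $K\cap\operatorname{supp}w$ by a single tree containing $o$. Bound the factor of one piece containing $o$ by $e$, and use that piece as a further disjoint witness for $\{|K|>m\}$.
\end{proof}

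The following hyperscaling inequality is known \cite{H21}. We include a short proof.

\begin{lemma}\label{lem:hyper}
If \eqref{eq:vol} holds with $\delta>1$, then {\rm(T$_\delta$)} holds.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a nonempty finite set on which $\tau_{p_c}(o,\cdot)>t$. Take $m=\lceil|\Lambda|^{\delta/(\delta+1)}\rceil$ and $w=\one_\Lambda/m$, so that $\pi_mw(V)\preceq1$ at $p_c$. By Lemma~\ref{lem:pieces},
\[
t|\Lambda|\le\bE_{p_c}|K\cap\Lambda|\le\bE_{p_c}\bigl[|K|;|K|\le m\bigr]+4m\,\bE_{p_c}\bigl[e^{w(K)/4};|K|>m\bigr]\preceq m^{1-1/\delta}.
\]
This rearranges to $|\Lambda|\preceq t^{-(\delta+1)/2}$.
\end{proof}

\section{Derivation of the inequality}

For a finite set $S$ and $y\in S$, define
\[
\cE^S_{q,h}(y)=\sum_{z\sim y,\ z\notin S}\bE_q^{G\setminus S}\bigl[1-e^{-h|K_z|}\bigr],
\qquad
\cE_{q,h}(S)=\sum_{y\in S}\cE^S_{q,h}(y).
\]
Thus $\cE_{q,h}(S)$ is the expected number of edges leaving $S$ whose outer endpoint is connected to a green vertex in $G\setminus S$.

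\begin{lemma}\label{lem:exit}
For every finite set $S$ and every $x\in S$,
\[
M(q,h)\le\sum_{y\in S}\tau_q(x,y)\bigl(h+\cE^S_{q,h}(y)\bigr).
\]
\end{lemma}

\begin{proof}
Take a simple open path from $x$ to a green vertex, and let $y$ be its last vertex in $S$. Either $y$ is green, or some neighbour $z\notin S$ of $y$ is connected to a green vertex in $G\setminus S$. In both cases this occurs disjointly from $\{x\leftrightarrow y\}$. Apply the BK inequality and sum over $y$ and $z$.
\end{proof}

\begin{lemma}\label{lem:sprinkle}
For $0\le q<p<1$ and $h>0$,
\[
\bE_p\Bigl[e^{-h|K|}\bigl(e^{(p-q)\cE_{q,h}(K)}-1\bigr);|K|<\infty\Bigr]\le M(p,h)-M(q,h).
\]
\end{lemma}

\begin{proof}
Put $\phi=(1-p)/(1-q)\le e^{-(p-q)}$. Let $\omega$ and $\omega'$ be percolation configurations with parameters $q$ and $1-\phi$, independent of each other and of the ghost field. Then $\omega\cup\omega'$ has law $\bP_p$, and we let $K$ be the cluster of $o$ in it. Let $\mathcal N$ be the event that $K$ is finite and has no green vertex.

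Let $\cC$ be the set of vertices connected to a green vertex in $\omega$. If $o\notin\cC$, let $L$ be the cluster of $o$ in the restriction of $\omega\cup\omega'$ to $G\setminus\cC$, and let $\Psi$ be the number of edges between $L$ and $\cC$. These edges are closed in $\omega$. Hence $\mathcal N$ occurs exactly when $o\notin\cC$, $L$ is finite, and all $\Psi$ edges are closed in $\omega'$. In that case $K=L$.

Condition on $\omega$, on the ghost field, and on the restriction of $\omega'$ to $G\setminus\cC$. This determines $L$ and $\Psi$, and each of the $\Psi$ edges is still closed in $\omega'$ independently with probability $\phi$. Therefore
\[
\bE[\phi^{-\Psi};\mathcal N]=\bP(o\notin\cC,\ |L|<\infty)\le1-M(q,h).
\]

Now fix a finite set $S$. The event $\mathcal N\cap\{K=S\}$ has probability $e^{-h|S|}\bP_p(K=S)$ and is independent of the edges and ghost field of $G\setminus S$. On this event, a vertex $z\notin S$ lies in $\cC$ if and only if $\omega$ connects it to a green vertex within $G\setminus S$. So the conditional mean of $\Psi$ is $\cE_{q,h}(S)$, and Jensen's inequality gives
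\[
\bE_p\bigl[e^{-h|K|}e^{(p-q)\cE_{q,h}(K)};|K|<\infty\bigr]\le\bE[\phi^{-\Psi};\mathcal N]\le1-M(q,h).
\]
To finish, subtract $\bE_pe^{-h|K|}=1-M(p,h)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Write $M=M(p_c,h)$ and let $S$ be $A$-sparse. We have $h\le2(1-e^{-h})\le2M$ and $\cE^S_{p_c,h}(y)\le DM$. Sum Lemma~\ref{lem:exit} over $x\in S$, and separate the terms according to whether $U_S(y)\le A$. This gives
\[
M|S|\le\sum_{y\in S}U_S(y)\bigl(h+\cE^S_{p_c,h}(y)\bigr)\le A\bigl(h|S|+\cE_{p_c,h}(S)\bigr)+\tfrac12M|S|.
\]
Hence $\cE_{p_c,h}(S)\ge(\frac M{2A}-h)|S|$, and the hypothesis yields $(p-p_c)\cE_{p_c,h}(S)\ge2h|S|$. The claim follows from Lemma~\ref{lem:sprinkle} with $q=p_c$, whose integrand is nonnegative.
\end{proof}

\section{Analysis of the inequality}

\subsection{Exponent inequalities below the critical point}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
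The left side of \eqref{eq:H} is nonnegative, so it is at least $n/\chi(p)-1$. Integrating gives
\begin{equation}\label{eq:int}
\bP_p(|K|\ge n)\le e\,\bP_{p'}(|K|\ge n)\exp[-(p'-p)n/\chi(p')]\qquad(p<p'<p_c).
\end{equation}
It suffices to prove that $\chi(p)\preceq(p_c-p)^{1-\kappa}$. Item 1 then follows from \eqref{eq:int} with $p'=(p+p_c)/2$. Item 2 follows from \cite[Theorem 1.2]{H20}, by which $\chi(p)\preceq(p_c-p)^{-\gamma}$ with $\gamma\ge1$ implies $\bE_p|K|^k\le k![C'/(p_c-p)]^{k(\gamma+1)-1}$.

Fix $p_0<p_2<p_c$ with $\chi(p_2)=2\chi(p_0)$, and let $p_1$ be their midpoint. Write $\chi=\chi(p_0)$, $t=p_1-p_0$ and $\zeta=\chi/t\ge1$. By \eqref{eq:int} and Markov's inequality at $p_2$,
\[
\bE_{p_1}|K|^2\preceq\sum_{n\ge1}\chi e^{-n/(2\zeta)}\preceq\chi\zeta.
\]
Let $f_p^S(y)=\sum_{z\sim y,\,z\notin S}\bE_p^{G\setminus S}|K_z|$, and define a finite measure $\mu$ on clusters by
\[
\mu[F]=\int_{p_0}^{p_1}\bE_p\bigl[F(K)(1+f_p^K(o))\bigr]\,dp.
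\]
We need three properties of $\mu$.

First, divide Lemma~\ref{lem:exit} by $h$ and let $h\downarrow0$. Taking $q=p$ and $S=K$ and summing over $x\in K$, we get $\chi(p)|K|\le\sum_{y\in K}U_K(y)(1+f_p^K(y))$. By \eqref{eq:MTP},
\begin{equation}\label{eq:mu1}
t\chi^2\le\mu\bigl[|K|U\bigr].
\end{equation}

Second, opening an edge from $y\in K$ to $z\notin K$ raises $|K|^k$ by at least $|K|^{k-1}|K_z|$. By Russo's formula and \eqref{eq:MTP}, the lower right derivative of $\bE_p|K|^k$ is at least $\bE_p[|K|^kf_p^K(o)]$. Thus $\mu[|K|^k]\le2\bE_{p_1}|K|^k$, and in particular
\begin{equation}\label{eq:mu2}
\mu\bigl[|K|\bigr]\preceq\chi,\qquad\mu\bigl[|K|^2\bigr]\preceq\chi\zeta.
\end{equation}

Third, conditioning once on $K$ and once on $K_z$ shows that
\[
\bE_p[F(K)f_p^K(o)]=\sum_{z\sim o}\bE_p\bigl[F(K)|K_z|;o\nleftrightarrow z\bigr]=\sum_{z\sim o}\bE_p\Bigl[|K_z|\,\bE_p^{G\setminus K_z}[F(K)];o\notin K_z\Bigr].
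\]
So $\mu$ is a positive mixture of the measures $\bP_p^H$ with $p<p_c$. The second bound of Lemma~\ref{lem:pair} therefore holds for $\mu$, with $\sigma$ computed at $p_c$. For $w=\one_{\Lambda_j}$, condition (T$_\kappa$) gives
\[
\sigma^2\le|\Lambda_j|\int_0^1\min\{|\Lambda_j|,Cu^{-(\kappa+1)/2}\}\,du\preceq|\Lambda_j|^{2\kappa/(\kappa+1)}\preceq2^{j\kappa}.
\]
Fix an odd $k\ge3$ with $\kappa(1-1/k)>2$, and write $Z_j=|K\cap\Lambda_j|$. We obtain
\begin{equation}\label{eq:mu3}
\mu[Z_j^k]\preceq2^{j\kappa(k-1)/2}\chi.
\end{equation}

By H\"older's inequality, \eqref{eq:mu2} and \eqref{eq:mu3},
\[
\mu\bigl[|K|Z_j\bigr]\le\mu\bigl[|K|\bigr]^{1-2/k}\mu\bigl[|K|^2\bigr]^{1/k}\mu[Z_j^k]^{1/k}\preceq\chi\,\zeta^{1/k}\,2^{j\kappa(1-1/k)/2}.
\]
Now use \eqref{eq:levels} with $2^J\asymp\zeta^{2/\kappa}$. By the choice of $k$, the sum over $j$ is dominated by its last term, so $\mu[|K|U]\preceq\chi\zeta^{1-2/\kappa}$. Together with \eqref{eq:mu1} this gives $t\chi\preceq(\chi/t)^{1-2/\kappa}$, that is,
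\[
p_2-p_0\preceq\chi(p_0)^{-1/(\kappa-1)}.
\]
The function $\chi$ is finite and continuous on $[0,p_c)$ and tends to infinity at $p_c$ \cite{AN,AB}. Summing over its successive doublings gives $p_c-p\preceq\chi(p)^{-1/(\kappa-1)}$, as required.
\end{proof}

\subsection{Exponent inequalities above the critical point}

From now on $p=p_c+\eps$ with $0<\eps\le\eps_0:=\min\{p_c,1-p_c\}/2$, and
\[
\cA_n=\{n\le|K|<2n\}.
\]
The next proof is a bootstrap. A bound on finite clusters limits the density of all large clusters. This makes $K$ sparser, which improves the bound on finite clusters.

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Call $a>0$ \textbf{good} if there is $\alpha>0$ such that, for all large $n$,
\[
\bP_{p_c+\eps}(n\le|K|<\infty)\le\exp(-n^\alpha)\qquad\text{for every }\eps\in[n^{-a},\eps_0].
\]
We also call $0$ good. If $a$ is good and $0<b<\beta$, then
\begin{equation}\label{eq:density}
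\bP_{p_c+\eps}(|K|\ge m)\le C_{a,b}(\eps^b+m^{-ab})\qquad(m\ge1,\ 0<\eps\le\eps_0).
\end{equation}
This is trivial if $a=0$ or $m$ is bounded. Otherwise it follows by raising $\eps$ to $\max\{\eps,m^{-a}\}$ and treating finite and infinite clusters separately.

The increasing affine map
\[
\Phi(a)=\frac{1-1/\delta+2\beta a}{\delta+1}
\]
is a contraction with fixed point $1/\Delta_*$. We claim that if $a<1/\Delta_*$ is good, then so is every $a'\in(a,\Phi(a))$.

Put $s=(\delta+1)/2$ and fix $0<\alpha<(\Phi(a)-a')/4$. Let $n$ be large, let $\eps\in[n^{-a'},\eps_0]$, and put $\rho=\max\{\eps,n^{-a}\}^\beta$. All $o(1)$ terms below are uniform in $\eps$, $m$ and $j$. Since $a\beta\le1/\delta$, we have $\rho\ge n^{-1/\delta}$, and \eqref{eq:density} gives
\[
\pi_m\le n^{o(1)}\rho\,(n/m)^{1/\delta}\qquad(1\le m\le n).
\]
Let $J$ be the largest integer with $2^{Js}\le n/\rho$, and note that $2^{J\delta/2}\le n$. By Lemma~\ref{lem:hyper}, $|\Lambda_j|\le n^{o(1)}2^{js}$ for $1\le j\le J$. Set $m_j=\lceil\frac12n2^{-(J-j)\delta/2}\rceil$. Then $m_j<n$ and $m_j\le n2^{-(J-j)\delta/2}$, and the preceding bounds give $\pi_{m_j}|\Lambda_j|/m_j\le n^{o(1)}$. Lemma~\ref{lem:pieces} with $w=\one_{\Lambda_j}/m_j$ now yields
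\[
\bP_p\bigl(\cA_n,\ |K\cap\Lambda_j|\ge n^\alpha m_j\bigr)\le\exp\bigl(n^{o(1)}-n^\alpha/4\bigr).
\]
If $\cA_n$ occurs and none of these $J$ events does, then $U\preceq Jn^{1+\alpha}2^{-J}$, by \eqref{eq:levels} and because $\delta\ge2$. For large $n$ this gives
\[
U\le A:=n^{1+2\alpha}(\rho/n)^{1/s}.
\]
A finite cluster that is not $A$-sparse contains some $y$ with $U_K(y)>A$. Hence, by \eqref{eq:MTP},
\[
\bP_p(\cA_n,\ K\text{ is not $A$-sparse})\le2n\,\bP_p(\cA_n,\ U>A)\le\exp(-n^\alpha/5).
\]

Take $h=n^{\alpha-1}$, so that $M(p_c,h)\succeq\bP_{p_c}(|K|\ge n)=n^{-1/\delta+o(1)}$. Since $\beta<s$, the quantity $\eps\rho^{-1/s}$ increases with $\eps$, and so it is at least $n^{-a'+a\beta/s}$. Therefore
\[
\frac{\eps M(p_c,h)}{Ah}\ge n^{-a'+a\beta/s+1/s-1/\delta-3\alpha+o(1)}=n^{\Phi(a)-a'-3\alpha+o(1)}\ge6.
\]
Proposition~\ref{prop:main} gives $\bP_p(\cA_n)\le\exp(-n^\alpha/5)+1/(2\sinh n^\alpha)$. The same bound holds with $2n,4n,\dots$ in place of $n$. Summing shows that $a'$ is good, which proves the claim.

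Iterating the claim from $a=0$ shows that every $a<1/\Delta_*$ is good, which gives item 1. For such an $a>0$, use \eqref{eq:density} when $m\le\eps^{-1/a}$ and item 1 for larger $m$. This gives
\[
\bE_p\bigl[|K|^k;|K|<\infty\bigr]\le\sum_{m\ge1}km^{k-1}\bP_p(m\le|K|<\infty)\le C_{a,b,k}\,\eps^{b-k/a}
\]
for small $\eps$. Item 2 follows by letting $a\uparrow1/\Delta_*$ and $b\uparrow\beta$.
\end{proof}

\subsection{The triangle condition}

Suppose that $\nabla<\infty$. Let $\rad(x)$ be the supremum of the open-path distances from $x$ to the vertices of its cluster. We use the following known estimates:
\begin{equation}\label{eq:known}
\bP_{p_c}(|K|\ge n)\asymp n^{-1/2},\quad
\bP_p(|K|\ge n)\preceq n^{-1/2}+\eps,\quad
\sup_{H,x}\bP_p^H(\rad(x)\ge r)\preceq\frac1r+\eps.
\end{equation}
The first is from \cite{AB,BA}; see \cite{H22a,H22b} for general transitive graphs. The other two are \cite[Lemma 2.1]{H22b}, which builds on \cite{KN09}. We also have $\tau_{p_c}^3(x,y)\le\nabla$ for all $x$ and $y$, because $\tau_{p_c}$ is positive definite \cite{AN}.

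By \eqref{eq:known}, $M(p_c,h)\succeq\sqrt h$ and $M(p,h)\preceq\sqrt h+\eps$ for $h\le1$. For $A\ge1$ we may therefore apply Proposition~\ref{prop:main} with $h=c\eps^2/A^2$, where $c$ is a small constant. The result is
\begin{equation}\label{eq:sparse}
\bP_p(|K|\ge n,\ K\text{ is $A$-sparse})\preceq\frac{\eps}{\sinh(c\eps^2n/A^2)}.
\end{equation}
Lemma~\ref{lem:hyper} gives (T$_2$), and hence
\begin{equation}\label{eq:l1}
\sum_x\tau_{p_c}(o,x)\one(\tau_{p_c}(o,x)>t)\preceq t^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:near}
Let $w(x)=\tau_{p_c}(o,x)\one(\tau_{p_c}(o,x)>\eps^2)$. There is $c>0$ such that
\[
\bE_p\bigl[e^{cw(K)};|K|>\eps^{-2}\bigr]\preceq\eps.
\]
\end{lemma}

\begin{proof}
Let $r=\lceil1/\eps\rceil$ and $\Gamma=\sup_{H,x}\bP_p^H(\rad(x)\ge r)$. Then $\Gamma\preceq\eps$, and $w(V)\preceq1/\eps$ by \eqref{eq:l1}. Let $\tilde\tau(x,y)$ be the $\bP_p$-probability that $x$ and $y$ are joined by an open path of length at most $4r$. Keeping each open edge with probability $p_c/p$ shows that $\tilde\tau\le(p/p_c)^{4r}\tau_{p_c}\preceq\tau_{p_c}$. Consequently
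\begin{equation}\label{eq:diagrams}
\sup_z\sum_{z',x}\tilde\tau(z,z')\tilde\tau(z',x)w(x)\preceq1
\quad\text{and}\quad
\sum_{x,y}w(x)\tilde\tau(x,y)w(y)\preceq1.
\end{equation}
Let $B_j$ be the set of vertices at open-path distance at most $j$ from $o$. Put $X=w(B_{2r})$ and $Y=w(K\setminus B_{2r})$. It suffices to prove the claim separately for $X$ and $Y$.

\emph{The bound for $X$.} Add a ghost field of intensity $\eps^2$, and let $\mathcal G$ be the event that $K$ has a green vertex. Suppose that $\mathcal G$ occurs and that $x_1,\dots,x_k\in B_{2r}$. Let $T$ be a breadth-first open spanning tree of $B_{2r}$, which has diameter at most $4r$. Take a simple open path from $o$ to a green vertex, and let $y$ be its last vertex in $B_{2r}$. The part of the path after $y$ shares no edge with $T$.

Remove from $T$ the edges of its path $P$ from $o$ to $y$. Each remaining component contains exactly one vertex of $P$. Within each component, pair the $x_i$ by edge-disjoint paths, adding the vertex of $P$ if their number is odd. This produces distinct indices $i_1,\dots,i_l$, a pairing of the other indices, and vertices $z_0=o,z_1,\dots,z_l$ in order along $P$, such that the following occur disjointly:
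\begin{itemize}
\item $z_{j-1}\leftrightarrow z_j$ and $z_j\leftrightarrow x_{i_j}$ for $1\le j\le l$, by paths of length at most $4r$;
\item $x_i\leftrightarrow x_{i'}$ for each pair $\{i,i'\}$, by a path of length at most $4r$;
\item $z_l$ is connected to a green vertex.
\end{itemize}
There are at most $\sum_{j\ge0}k!/(2^jj!)\le2\,k!$ choices for the indices and the pairing. The BK inequality and \eqref{eq:diagrams} give $\bE[X^k;\mathcal G]\le2\,k!\,C^kM(p,\eps^2)$ for $k\ge0$. Hence $\bE[e^{cX};\mathcal G]\preceq\eps$ for small $c$. This suffices, because $\mathcal G$ has conditional probability at least $1-e^{-1}$ given any configuration with $|K|>\eps^{-2}$.

\emph{The bound for $Y$.} Reveal $B_{r-1}$ and all edges touching it. This determines whether $\rad(o)\ge r$, and leaves independent percolation on $H=G\setminus B_{r-1}$. If $x\in K\setminus B_{2r}$, then the first $r$ steps of a geodesic from $x$ to $o$ lie in $H$, so $\rad(x)\ge r$ in $H$. This has two consequences. First, by transitivity, $\tau_p\le\tilde\tau+\Gamma^2$, so the quantity $\sigma^2$ of Lemma~\ref{lem:pair} is bounded. Second,
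\[
\bE_p[e^Y-1]\le\Gamma\sup_H\bE_p^He^{W},\qquad\text{where }W=\sum_{x\in H}w(x)\one(\rad(x)\ge r).
\]

Expand $W^k$ as a sum over $x_1,\dots,x_k$, and partition the indices according to which points share a cluster. Reveal these clusters one at a time. Given the earlier ones, each is a percolation cluster in a subgraph of $G$. After summing over the points, a block of size one contributes at most $b_1=\Gamma w(V)\preceq1$, and a block of size $l\ge2$ contributes at most $b_l=\bE_p\sum_\cK w(\cK)^l$. The exponential formula for set partitions, the inequality $e^u-1-u\le2(\cosh u-1)$, and Lemma~\ref{lem:pair} give
\[
\bE_p^He^W\le\exp\Bigl(\sum_{l\ge1}\frac{b_l}{l!}\Bigr)\le\exp\bigl(b_1+2e^{\sigma^2/2}\bigr)\preceq1.
\]
Thus $\bE_p[e^Y-1]\preceq\eps$. Since $\bP_p(|K|>\eps^{-2})\preceq\eps$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
Write $\lambda=\eps^2n$. For $\lambda\le2$ the upper bound follows from \eqref{eq:known}, so suppose that $\lambda\ge2$. Let $w$ be as in Lemma~\ref{lem:near}, and let
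\[
w'(x)=\tau_{p_c}(o,x)\,\one\bigl(\eps^2\lambda^{-2/3}<\tau_{p_c}(o,x)\le\eps^2\bigr).
\]
On $\cA_n$ we have $U\le w(K)+w'(K)+2\lambda^{1/3}$. By \eqref{eq:l1}, $w'(V)\preceq\lambda^{1/3}/\eps$. Apply Lemma~\ref{lem:near} to $w$, and apply the second bound of Lemma~\ref{lem:pieces} to $w'$ with $m=\lfloor\eps^{-2}\rfloor$. By the Cauchy--Schwarz inequality,
\[
\bE_p[e^{cU};\cA_n]\preceq\eps\exp(C\lambda^{1/3}).
\]
Let $A$ be a sufficiently large constant multiple of $\lambda^{1/3}$. By Markov's inequality and \eqref{eq:MTP},
\begin{align*}
\bP_p(\cA_n,\ K\text{ is not $A$-sparse})
&\preceq\bE_p\Bigl[\frac1{|K|}\sum_{y\in K}U_K(y)\one(U_K(y)>A);\cA_n\Bigr]\\
&=\bE_p\bigl[U\one(U>A);\cA_n\bigr]\preceq\eps\exp(-\lambda^{1/3}).
\end{align*}
Together with \eqref{eq:sparse}, this gives $\bP_p(\cA_n)\preceq\eps\exp(-c\lambda^{1/3})$. Sum over $n,2n,4n,\dots$. Since $\eps=\lambda^{1/2}n^{-1/2}$, the upper bound follows after decreasing $c$.

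The lower bound is a standard change of measure; compare \cite[Section 4]{H22b}. Choose a constant $L$ such that $\mathcal B=\{n\le|K|\le Ln\}$ satisfies $\bP_{p_c}(\mathcal B)\succeq n^{-1/2}$. Each subgraph that can be the cluster of $o$ on $\mathcal B$ has $\bP_q$-probability $q^a(1-q)^b$ with $a+b\le DLn$. The Cauchy--Schwarz inequality therefore gives
\[
\bP_{p_c}(\mathcal B)^2\le e^{C\eps^2n}\,\bP_{p_c+\eps}(\mathcal B)\,\bP_{p_c-\eps}(\mathcal B),
\]
and the last factor is $O(n^{-1/2})$. The moment estimates follow by summing the two tail bounds.
\end{proof}

\subsection{High-dimensional lattices}

To prove Theorem~\ref{thm:Zd}, we show that $K$ is very likely to be $A$-sparse for a \emph{constant} $A$ in the stated range. Step 3 below adapts the block exploration of Kozma and Nachmias \cite{KN11}.

\begin{proof}[Proof of Theorem~\ref{thm:Zd}]
The hypothesis implies that $\nabla<\infty$. Let $\eps$ be small, put $\ell=\log(1/\eps)$ and $\lambda_0=\eps^{3-d/2}$, and let $\xi$ be the power of $2$ in $[\eps^{-1/2},2\eps^{-1/2})$. We will prove that
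\begin{equation}\label{eq:goal}
\bP_p(\cA_n)\preceq\eps\exp[-c\min\{\lambda,\lambda_0\}]\qquad\text{whenever }2\le\lambda:=\eps^2n\le\lambda_0^3.
\end{equation}
The theorem follows by summing over the $O(\ell)$ dyadic scales in this range and using Theorem~\ref{thm:triangle} outside it. Call an event \textbf{negligible} if its intersection with $\cA_n$ obeys a bound of the form \eqref{eq:goal}. We work on $\cA_n$ throughout, and measure distances in the supremum norm.

Fix a large constant $C_1$. For $\rho\ge C_1\eps$ put $m(\rho)=\lceil(C_1/\rho)^2\rceil$. Then $m(\rho)<n$, so $K\subseteq\cL_{m(\rho)}$, and $\pi_{m(\rho)}\le\rho/4$ by \eqref{eq:known}. Lemma~\ref{lem:pieces} with $w=\one_\Lambda/m(\rho)$ gives
\begin{equation}\label{eq:cost}
\bP_p\bigl(|\cL_{m(\rho)}\cap\Lambda|\ge\rho|\Lambda|\bigr)\le\exp(-c\rho^3|\Lambda|)
\end{equation}
for every finite set $\Lambda$.

For each power of two $s\le\xi$, partition $\Z^d$ into dyadic cubes $Q$ of side $s$, called $s$-cubes. The \textbf{density} of $Q$ is $\rho_Q=|K\cap Q|/s^d$, and we put
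\[
\Sigma_s=s^{d+4}\sum_Q\rho_Q^3.
\]
The cubes of density at most $\rho$ contribute at most $2ns^4\rho^2$ to $\Sigma_s$. Only $e^{O(\ell)}$ cubes lie within distance $2n$ of $o$. So if $\rho\ge C_1\eps$ and $\rho^3s^d\ge\ell^2$, then \eqref{eq:cost} and a union bound give, for every $k\ge1$,
\begin{equation}\label{eq:cubes}
\bP_p(\cA_n,\text{ at least $k$ of the $s$-cubes have density at least }\rho)\le\exp(-ck\rho^3s^d).
\end{equation}

Write $U_K=U'+U''$, where $U'(y)$ collects the terms with $|x-y|\le\xi$. Then $U'(y)\preceq\sum_{s\le\xi}s^{2-d}|K\cap(y+[-s,s]^d)|$. Each of these boxes is covered by the $s$-cube of $y$ and its neighbours, so Minkowski's inequality gives
\begin{equation}\label{eq:mink}
\Bigl(\sum_{y\in K}U'(y)^2\Bigr)^{1/2}\preceq\sum_{s\le\xi}\Sigma_s^{1/2}.
\end{equation}

\emph{Step 1: large scales.} By \eqref{eq:cubes} with $s=\xi$ and $k=1$, outside a negligible event every $\xi$-cube has density less than $C_1\eps$. Put $R=\max\{\xi,(n/\eps)^{1/d}\}$. Treating distances below and above $R$ separately, we then have
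\[
U''(y)\preceq\eps R^2+nR^{2-d}\preceq\eps R^2\qquad\text{for every }y.
\]

\emph{Step 2: scales $\ell^2\le s\le\xi$.} Consider the $O(\ell^2)$ pairs $(s,\rho)$ with $\rho=2^iC_1\eps\le1$ for some $i\ge0$ and $\rho^3s^d\ge\ell^2$. By \eqref{eq:cubes}, the probability that more than $\lambda/(\rho^3s^d)$ of the $s$-cubes have density at least $\rho$ is at most $\exp(-c\max\{\lambda,\ell^2\})$. The union of these events is negligible.

Outside this union, for each such pair the $s$-cubes with density in $[\rho,2\rho)$ contribute at most $8s^4\lambda$ to $\Sigma_s$. By Step 1 every $s$-cube has density at most $C_1\eps(\xi/s)^d$, so only $O(\log(2\xi/s))$ values of $\rho$ contribute. All other $s$-cubes have density at most $2\max\{C_1\eps,(\ell^2/s^d)^{1/3}\}$. Since $d\ge7$, we obtain
\[
\Sigma_s/n\preceq(s/\xi)^4\log(2\xi/s)+(\ell^2/s)^{2/3}.
\]

\emph{Step 3: scales $s<\ell^2$.} Take $\rho=C_1s^{-9/4}$ and $m=m(\rho)=\lceil s^{9/2}\rceil$. Call an $s$-cube $Q$ \textbf{bad} if $|\cL_m\cap Q|\ge\rho s^d$. This event depends only on the edges in the $m$-neighbourhood of $Q$. By \eqref{eq:cost} and $d\ge7$, its probability is at most $\exp(-cs^{1/4})$. The cubes that are not bad contribute $O(ns^{-1/2})$ to $\Sigma_s$.

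Tile $\Z^d$ by blocks of side $L=6m$, and consider the $2^d$ translates of this tiling by vectors in $\{0,3m\}^d$. The $m$-neighbourhood of any $s$-cube lies within a block of one of these tilings. Call a block bad if it contains the $m$-neighbourhood of a bad cube. This depends only on the edges inside the block, and has probability at most $u=\min\{1,L^d\exp(-cs^{1/4})\}$.

Fix one tiling, and reveal all edges between distinct blocks. Then repeatedly choose an unrevealed block containing a vertex already known to lie in $K$, and reveal the edges inside it. This reveals exactly the blocks that meet $K$, of which there are fewer than $2n$ on $\cA_n$. Given the past, each new block is bad with probability at most $u$. Put $v=C_2s^{-d-5}L^{-d}$, where $C_2$ is so large that $v\ge12u$ for every $s$. By Chernoff's bound, the probability that at least $vn$ of the first $2n$ revealed blocks are bad is at most $2^{-vn}\le2^{-\lambda/\eps}$.

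The union of these events over all tilings and all $s<\ell^2$ is negligible. Outside it, $K$ meets $O(ns^{-d-5})$ bad $s$-cubes, and each contributes at most $s^{d+4}$ to $\Sigma_s$. Hence $\Sigma_s/n\preceq s^{-1/2}$.

\emph{Conclusion.} By Steps 2 and 3 and \eqref{eq:mink}, outside a negligible event we have $\sum_{y\in K}U'(y)^2\preceq n$. Let $A$ be a large constant multiple of $\eps R^2\ge1$. By Step 1, $U''\le A/2$, and so $U_K\one(U_K>A)\le4(U')^2/A$. It follows that $K$ is $A$-sparse if the constant is large enough.

If $R=\xi$ then $A\asymp1$. Otherwise $\lambda/A^2\asymp\eps R^{d-4}\ge\lambda_0$. In both cases \eqref{eq:sparse} yields \eqref{eq:goal}.
\end{proof}

\end{document}
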